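# Navarro's Galois refinement of the Alperin weight conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the blockwise Galois–Alperin weight conjecture: for every finite group and every prime $p$, there is a block-preserving bijection between irreducible Brauer characters and conjugacy classes of weights that commutes with $\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. Moreover, the two sets afford isomorphic permutation modules over $\mathbb Z_p$ for the joint action of Galois and group automorphisms. We deduce the Alperin–McKay–Navarro conjecture for all blocks with abelian defect groups. The proof counts covers of a Tate curve whose gluing map is twisted by a field automorphism.

## 1. Introduction

Fix a prime $p$ and a finite group $G$. Characters take values in $\overline{\mathbb Q}_p$, and we put $\mathcal H=\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$.

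A *weight* of $G$ is a pair $(Q,\psi)$, where $Q$ is a $p$-subgroup and $\psi\in\mathrm{Irr}(N_G(Q)/Q)$ has defect zero. It belongs to the block $B$ if the block of $N_G(Q)$ containing $\psi$ induces to $B$. Let $\mathrm{Wgt}(B)$ be the set of $G$-classes of such weights. The stabilizer $\mathcal A_B$ of $B$ in $\mathrm{Aut}(G)\times\mathcal H$ acts on $\mathrm{IBr}(B)$ and on $\mathrm{Wgt}(B)$.

### Previous results

Alperin [Al] conjectured that $|\mathrm{IBr}(B)|=|\mathrm{Wgt}(B)|$. Navarro [N2] conjectured that each $\sigma\in\mathcal H$ fixes equally many elements of the two sets.

For $p$-solvable groups, Puig [Pu] constructed a bijection compatible with group automorphisms, and Turull [Tu] proved Navarro's conjecture. Feng, Fu and Zhou [FFZ1, FFZ2] reduced Navarro's conjecture to conditions on simple groups, and proved its block-free form for groups with abelian Sylow $2$-subgroups. Further families are treated in [DHZ, Zh]. Huang and Yılmaz [HY] reformulated it as an alternating sum.

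For arbitrary finite groups, the best previous result is the numerical equality $|\mathrm{IBr}(B)|=|\mathrm{Wgt}(B)|$, in a September 2026 preprint of OpenAI [OA]. That result asserts no equivariance.

### New results

**Theorem A.** *Let $B$ be a $p$-block of a finite group $G$.*

1. *Every $\gamma\in\mathcal A_B$ fixes equally many elements of $\mathrm{IBr}(B)$ and of $\mathrm{Wgt}(B)$.*
2. *The $\mathcal A_B$-modules $\mathbb Z_p[\mathrm{IBr}(B)]$ and $\mathbb Z_p[\mathrm{Wgt}(B)]$ are isomorphic.*

The group $\mathcal H$ acts on Brauer characters and weights through a cyclic quotient. So (1) gives a block-preserving $\mathcal H$-equivariant bijection, and proves Navarro's conjecture.

A *chain* is a sequence $C=(1=Q_0<Q_1<\dots<Q_m)$ of $p$-subgroups, with $m\ge0$. Write $|C|=m$, and let $G_C$ be its stabilizer. We say that a character of a subgroup *belongs to $B$* if its block induces to $B$. Theorem A will follow from the next result.

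**Theorem B.** *Let $B$ have positive defect and let $\gamma\in\mathcal A_B$. Then $\sum(-1)^{|C|}=0$, where the sum runs over the $\gamma$-stable $G$-orbits of pairs $(C,\chi)$ with $\chi\in\mathrm{Irr}(G_C)$ belonging to $B$.*

**Corollary C.** *Let $B$ have abelian defect group $D$, and let $b$ be its Brauer correspondent in $N_G(D)$. Every $\gamma\in\mathcal A_B$ stabilizing $D$ fixes equally many elements of $\mathrm{Irr}(B)$ and $\mathrm{Irr}(b)$, and equally many elements of $\mathrm{IBr}(B)$ and $\mathrm{IBr}(b)$.*

All ordinary characters in Corollary C have height zero, by Kessar and Malle [KM]. So the Alperin–McKay–Navarro conjecture, in its original fixed-point form [N2, Conjecture B], holds for all blocks with abelian defect groups. This appeal to [KM] is our only use of the classification of finite simple groups.

We do not prove the stronger statement of [FFZ1], that one bijection is equivariant under the whole of $\mathrm{Aut}(G)\times\mathcal H$. Theorem A(2) is its $p$-adic linearization. It gives an equivariant bijection for every subgroup of $\mathcal A_B$ that acts through a group which is cyclic modulo a normal $p$-subgroup.

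### Method and credit

The passage from chains to weights follows Knörr and Robinson [KR]; compare [HY]. From [OA] we take the following strategy. One takes $p^k$-th powers of a central element supported on $p$-singular elements. Their traces count covers of a genus-one curve with independent branch points. One then shows that a cover in a small orbit of a suitable $p$-group has a monodromy group with a nontrivial normal $p$-subgroup.

A Galois twist replaces the commutator in the surface relation by $ab^{\kappa}a^{-1}b^{-1}$, so the trace no longer counts covers of a surface. We realize it instead on the quotient of $\mathbb G_m^{\rm an}$ by a *semilinear* automorphism (§§5–6). Counting these covers requires a rigidity theorem that is uniform in the number of branch points (§4). The normal $p$-subgroup comes from the radii of convergence of a $p$-adic differential module (§3). No result of [OA] is used.

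## 2. From chains to weights

Fix $\gamma=(\alpha,\sigma)$. Suppose that $\sigma$ raises $|G|$-th roots of unity to the power $\kappa$. Choose $\kappa'$ with $\kappa\kappa'\equiv1 \pmod{|G|}$, and put
$$\theta(g)=\alpha(g)^{\kappa'}.$$
Then $\gamma\psi=\psi\circ\theta^{-1}$ for every ordinary or Brauer character $\psi$ of a subgroup. The linear extension of $\theta$ therefore sends the central idempotent $e_\chi$ to $e_{\gamma\chi}$. It is an algebra automorphism of $Z(\overline{\mathbb Q}_pG)$, and for central $\xi$,
$$\mathrm{Tr}\big(\theta\circ\xi\mid Z(\overline{\mathbb Q}_pG)\big)=\sum_{\gamma\chi=\chi}\omega_\chi(\xi).\tag{2.1}$$

If $\gamma$ stabilizes the $G$-class of a chain $C$, we adjust $\alpha$ by an inner automorphism to obtain $\gamma_C=(\alpha_C,\sigma)$ stabilizing $C$. We write $\theta_C$ for the corresponding map.

The group $G_C$ is obtained by successively taking normalizers of $Q_m,Q_{m-1},\dots,Q_1$. Thus block induction is defined and transitive for $G_C$, and for its normalizers of $p$-subgroups and centralizers of $p$-elements. We use standard block theory as in [N1].

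**Lemma 2.1** ([KR]). *Let $U\ne1$ be a $p$-subgroup. The chains normalized by $U$ admit an involution that changes $|C|$ by one. It is natural in $(G,U)$ and does not change $G_C\cap N_G(U)$.*

*Proof.* Take the largest $i$ with $U\not\le Q_i$. Delete $Q_iU$ if it equals $Q_{i+1}$, and insert it otherwise. ∎

If $\mathcal X$ is a set of tuples whose first entry is a chain $C$, let $\langle\mathcal X\rangle$ be the sum of $(-1)^{|C|}$ over its $\gamma$-stable $G$-orbits.

**Theorem B implies Theorem A(1).** Blocks of defect zero are trivial, so let $B$ have positive defect. In the following sets, all characters belong to $B$:

- $\mathcal X=\{(C,\chi):\chi\in\mathrm{Irr}(G_C)\}$;
- $\mathcal X'=\{(C,u,\beta):u\in G_C\text{ a }p\text{-element},\ \beta\in\mathrm{IBr}(C_{G_C}(u))\}$;
- $\mathcal L=\{(C,\beta):\beta\in\mathrm{IBr}(G_C)\}$;
- $\mathcal W=\{(C,Q,\psi):(Q,\psi)\text{ a weight of }G_C\}$.

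Here $\gamma$ acts on $u$ by $\theta$. By Brauer's second main theorem, the maps $\chi\mapsto(g\mapsto\chi(ug))$ give a linear isomorphism from $\overline{\mathbb Q}_p[\mathcal X/G]$ to $\overline{\mathbb Q}_p[\mathcal X'/G]$. It preserves $|C|$ and commutes with $\gamma$. Lemma 2.1 with $U=\langle u\rangle$ cancels the terms with $u\neq1$. Hence
$$\langle\mathcal L\rangle=\langle\mathcal X'\rangle=\langle\mathcal X\rangle=0.\tag{2.2}$$

Every element of $\mathcal W$ has $Q\ne1$. Indeed, a defect-zero character of $G_C$ forces $|C|=0$, and $B$ contains no such character. Lemma 2.1 with $U=Q$ gives $\langle\mathcal W\rangle=0$.

Now use induction on $|G|$. If $O_p(G)=1$, then $G_C<G$ whenever $|C|>0$. By induction, applied to $\gamma_C$, these chains contribute equally to $\langle\mathcal L\rangle$ and $\langle\mathcal W\rangle$. The trivial chain therefore also contributes equally, which is the assertion.

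If $O_p(G)\neq1$, inflation identifies the irreducible Brauer characters and the weights of $G/O_p(G)$ with those of $G$. On both sides, $B$ corresponds to the union of the blocks it dominates. For weights, this holds because restriction of coefficients to a subgroup containing $O_p(G)$ commutes with passing to the quotient. Induction applies again. ∎

**Proof of Corollary C.** Apply the second main theorem as above, and then Theorem A(1) to the groups $C_G(u)$. The number of $\gamma$-fixed elements of $\mathrm{Irr}(B)$ becomes the number of $\gamma$-stable classes of triples $(u,Q,\psi)$, where $(Q,\psi)$ is a weight of $C_G(u)$ belonging to $B$.

For such a triple $u\in Q$, so $C_G(Q)\le C_G(u)$. The character $\psi$ lies over a defect-zero character of $QC_G(Q)/Q$. This gives a self-centralizing $B$-subpair, so after conjugation $C_D(Q)\le Q\le D$. Hence $Q=D$.

By the first main theorem, the classes of triples for $B$ and for $b$ now coincide. The triples with $u=1$ give the statement for Brauer characters. ∎

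## 3. Covers of annuli and normal $p$-subgroups

We use Berkovich spaces [Be], with valuation normalized by $v(p)=1$. For an interval $I$, let $A(I)$ be the annulus $v(z)\in I$. A *$G$-cover* of a curve is a finite normal cover with a right $G$-action that is an étale $G$-torsor outside a discrete set. It need not be connected.

In this section $K\supset\overline{\mathbb Q}_p$ is a complete field with divisible value group. It has an element $t$ with $|t|=1$ and a derivation $\partial$ such that
$$\partial t=1,\qquad |\partial^k/k!|\le1\quad(k\ge0).$$
Put $\partial z=0$, and let $F_r$ be the completion of $K(z)$ for the Gauss norm with $v(z)=r$. The displayed bounds hold on $F_r$, and they persist in unramified extensions [KX, Lemma 1.4.5].

Let $V$ be a finite-dimensional $\partial$-module over $F_r$. Its *radius* is the supremum of the $\lambda\le1$ such that $|\partial^km/k!|\lambda^k\to0$ for all $m\in V$. Call an element $m$ *convergent* if this limit is zero for every $\lambda<1$.

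Let $M$ be a locally free $\partial$-module of rank $d$ on an annulus over $K$. List the radii of the Jordan–Hölder factors of $M\otimes F_r$, each repeated according to its dimension, as $p^{-f_j(r)}$ with $f_1(r)\ge\dots\ge f_d(r)\ge0$. The radius of $M\otimes F_r$ is then $p^{-f_1(r)}$. We use two results of Kedlaya and Xiao [KX, Theorems 2.2.6 and 2.3.5].

**(KX1)** Each function $f_1+\dots+f_j$ is continuous and convex, with slopes in $\frac1{d!}\mathbb Z$.

**(KX2)** Suppose that $f_1+\dots+f_j$ is affine and $f_j>f_{j+1}$ on an open interval $I$. Then on $A(I)$ there is a decomposition $M=M'\oplus M''$ of $\partial$-modules, where $M'$ accounts for $f_1,\dots,f_j$ and $M''$ for the others.

Our modules are the algebras of functions on covers. The derivation extends uniquely to the function algebra of a cover away from the branch points. It also preserves regular functions above any branch point $c\in K$ with $\partial c=0$. Indeed, a local parameter there satisfies $y^e=a(z-c)$ with $a$ in the residue field, so $\partial y=y\,\partial a/(ea)$.

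**Lemma 3.1.** *For the algebra of a $G$-cover with $|G|\le d$, we have $f_1\le2d$.*

*Proof.* By continuity we may take $r\in v(K^\times)$. Then $M\otimes F_r$ is a product of Galois extensions $L/F_r$. The value group is divisible, so their inertia groups are $p$-groups. Thus $L$ is obtained from an unramified extension by Kummer steps $L_1\subset L_2=L_1(y)$, with $y^p=a\in L_1$.

For $x=\sum_{j<p}x_jy^j$ with $x_j\in L_1$, projection onto eigenspaces gives $|x_jy^j|\le p|x|$. Also $\partial y=y\,\partial a/(pa)$. Hence $|\partial|_{L_2}\le p^2|\partial|_{L_1}$. It follows that $|\partial|_L\le d^2$, and so $f_1\le1+2\log_pd\le2d$. ∎

**Proposition 3.2.** *For every $d$ there is a rational number $w(d)>0$ with the following property. Let $Z\to A([-1,1])$ be a connected Galois cover over $K$, with group $E$ of order at most $d$. Assume that:*

- *its ramification index $e$ at $z=t$ is divisible by $p$;*
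- *its other branch points lie in $K$ and are killed by $\partial$;*
- *it is connected over every closed subannulus of width $w(d)$ with rational ends.*

*Then $O_p(E)\ne1$.*

The cover need not be geometrically connected, and the number of branch points is unrestricted.

*Proof.* Let $M$ be the algebra of the cover. It is a $\partial$-module on each side of the circle $v(z)=0$.

*Step 1: for rational $0<r<1$, one of $f_1(r)$ and $f_1(-r)$ is positive.*

Put $\Delta=(z-t)\partial$ and
$$\Delta_k=\frac{(z-t)^k\partial^k}{k!}=\frac{\Delta(\Delta+1)\cdots(\Delta+k-1)}{k!}.$$
Let $\mathfrak n$ be a maximal ideal above $z=t$. The local equation $y^e=a(z-t)$ shows that $\Delta$ preserves $M$ and $\mathfrak n$, and acts on $\mathfrak n/\mathfrak n^2$ as $-1/e$. So $\Delta_k$ acts on $\mathfrak n/\mathfrak n^2$ by a scalar of absolute value at least $p^k$.

Suppose that $f_1(r)=f_1(-r)=0$. Over $A([-r,r])$ the module $M$ is free, and the norm defined by a basis is the maximum of the two boundary norms. On this annulus $|z-t|\le p^r<p$. Therefore $|\Delta_km|\,p^{-k}\to0$ for every section $m$. Passing to $M/\mathfrak n^2$ gives a contradiction.

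*Step 2: a decomposition on an annulus of definite width.*

On $(0,1]$ the functions $r\mapsto(f_1+\dots+f_j)(\pm r)$ are convex, with values in $[0,2d^2]$. On $[\frac14,\frac34]$ their slopes therefore lie in $[-8d^2,8d^2]\cap\frac1{d!}\mathbb Z$. So the total number of their break points there is bounded in terms of $d$.

For a suitable $w(d)$, all the $f_j(\pm r)$ are thus affine on some open subinterval of length $2w(d)$. Each is either identically zero or everywhere positive on it. By Step 1, $f_1$ is positive for one choice of sign. The last $f_j$ is zero, because $M$ contains the trivial module.

Apply (KX2) and restrict to a closed annulus of width $w(d)$ with rational ends. We obtain $M=M'\oplus M''$ with $M'\ne0$, where all radii of $M'$ are less than $1$ and all radii of $M''$ equal $1$.

*Step 3: the normal subgroup.*

Fix a rational $r$ in this last interval. Then $M''\otimes F_r$ is exactly the set of convergent elements of $M\otimes F_r$. By the Leibniz rule, $M''$ is a subalgebra of $M$. It is $E$-stable because $E$ commutes with $\partial$.

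By hypothesis $M$ is a domain. Galois theory gives $\mathrm{Frac}(M'')=\mathrm{Frac}(M)^N$ for a normal subgroup $N$ of $E$, and $N\ne1$ because $M'\ne0$.

The group $N$ acts trivially on $M''\otimes F_r$. This algebra contains the product of the maximal unramified subextensions of the factors of $M\otimes F_r$. Hence $N$ lies in an inertia group, and is a $p$-group. ∎

## 4. Moving a distant branch point

Let $\Omega\supset\overline{\mathbb Q}_p$ be complete and algebraically closed, with value group $\mathbb Q$. Covers of $\mathbb P^{1,\rm an}_\Omega$ are algebraic, by GAGA.

**Lemma 4.1.** *Let $Y$ be a $G$-cover of $A((a,b))$, and let $a<b'<b$. The restriction of $Y$ to $A((a,b'))$ extends to a $G$-cover of the disc $v(z)>a$, with finitely many new branch points. The same holds at the other end.*

*Proof.* Choose an irrational $r\in(b',b)$, and let $F$ be the completion of $\Omega(z)$ at the Gauss point $v(z)=r$. The absolute Galois group of $F$ is a decomposition subgroup of that of $\Omega(z)$. It is prosolvable, because the residue field of $F$ is algebraically closed. By Tsen's theorem, both groups have cohomological dimension at most one.

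We claim that every continuous homomorphism from the Galois group of $F$ to a finite solvable group $D$ extends to the Galois group of $\Omega(z)$. Let $N$ be a minimal normal subgroup of $D$, of exponent $\ell$. By induction the homomorphism extends modulo $N$. That extension lifts to $D$, by cohomological dimension one. The restriction of the lift differs from the given homomorphism by a cocycle, so it suffices to show that
$$H^1(\Omega(z),N)\to H^1(F,N)$$
is onto.

The module $N$ is a quotient of a sum of modules induced from $\mu_\ell$ over a finite extension $L/\Omega(z)$. Since $H^2(F,-)=0$, it suffices to treat these induced modules. For them the map is $L^\times/\ell\to(L\otimes F)^\times/\ell$, which is onto by weak approximation. This proves the claim.

So some $G$-cover of $\mathbb P^1$ agrees with $Y$ over $F$. The isomorphism spreads to a neighbourhood of the Gauss point [Be, §3.4]. As $r$ is irrational, this neighbourhood contains an open annulus around $r$. Glue along that annulus. ∎

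Put $d=|G|$ and $R=2d\cdot d!$. Let $a<b$ be rational, and let $S\subset\mathbb P^1(\Omega)$ be finite. Consider the closed discs
$$D_+=\{v(z)\ge b+R\},\qquad D_-=\{v(z)\le a-R\}$$
in $\mathbb P^1$, and choose $z_\pm\in D_\pm(\Omega)\setminus S$.

Let $\mathcal M\to\mathbb P^1\setminus(S\cup\{z_\pm\})$ be the Hurwitz curve. Its fibre at $x$ classifies $G$-covers of $\mathbb P^1$ unramified outside $S\cup\{x\}$, with chosen points above $z_+$ and $z_-$. It is finite étale. It carries a universal cover $Y$, since these objects have no automorphisms.

**Proposition 4.2 (rigidity).** *Let $T$ be a connected component of the preimage of $A((a,b))\setminus S$ in $\mathcal M^{\rm an}$. For $m_0,m_1\in T(\Omega)$, the covers $Y_{m_0}$ and $Y_{m_1}$ are isomorphic over $D_+$ and over $D_-$.*

*Proof.* By symmetry, consider $D_+$. By semistable reduction, the part of $T$ above a sufficiently thin annulus at either end of $A((a,b))$ is a disjoint union of open annuli. Glue a disc along each of them, and fill in the punctures above $S$. This embeds $T$ in a smooth projective curve $\overline T$. Let $\Sigma\subset\overline T$ consist of the punctures and the centres of the new discs.

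Let $\Omega'\supset\Omega$ be any complete algebraically closed field, and let $z_1\in D_+(\Omega')\setminus S$. The fibres of $Y$ above $z_1$ form a $G$-torsor $Y^{z_1}\to T_{\Omega'}$.

*Step 1: this torsor extends to $(\overline T\setminus\Sigma)_{\Omega'}$.*

Let $t$ be the coordinate on an end annulus. Sufficiently near the end, semistable reduction shows that each component of $Y^{z_1}$ is an annulus. In a coordinate $y$ on it, the map is
$$t=c\,y^m(1+g(y)),\qquad m\ge1,\quad |g|<1.$$
It suffices to show that $p\nmid m$. For then $1+g$ has an $m$-th root, so the component is given by $t^{1/m}$ and extends over the punctured disc.

Let $K$ be the completed residue field at a type 2 point of the skeleton of this part of the end annulus. Rescale $t$ so that $|t|=1$ there, and put $\partial=d/dt$. Let $M$ be the algebra of $Y_K$ over the disc $v(z)\ge b$. All branch points in this disc lie in $\Omega$, so $M$ is a $\partial$-module.

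Form $f_1(r)$ for $r\ge b$, using the coordinate $z-z_+$. The chosen point above $z_+$ splits the cover near $z_+$, so $f_1(r)=0$ for large $r$. By (KX1), the slope of $f_1$ is at most $-1/d!$ wherever $f_1$ is positive. Lemma 3.1 now gives $f_1(b+R)=0$.

By the maximum principle, every element of $M$ is convergent for the norm over $D_+$. The same is then true in the fibre at $z_1$. Let $L$ be a field factor of that fibre. The map
$$x\mapsto\sum_k\frac{\partial^kx}{k!}X^k$$
is a ring homomorphism from $L$ to the analytic functions on the open unit disc over $L$. Nonzero elements map to units, so $|\partial x|\le|x|$ on $L$. Apply this to $x=y$ in
$$\frac1t=\Big(m+\frac{yg'(y)}{1+g(y)}\Big)\frac{\partial y}{y}.$$
Since $|yg'(y)|\le|g|<1$, we obtain $|m|=1$.

*Step 2: conclusion.*

The étale fundamental group of $\overline T\setminus\Sigma$ is topologically finitely generated, and is unchanged by extension of the algebraically closed base field. So a single finite étale cover of $\overline T\setminus\Sigma$, defined over $\Omega$, trivializes every $Y^{z_1}$ for every $\Omega'$. In the preimage of $T$, choose a connected affinoid $T'$ containing lifts of $m_0$ and $m_1$.

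The torsor $Y$ on $(D_+\setminus S)\times T'$ is trivial on every geometric fibre over $D_+\setminus S$. Since $T'$ is affinoid, the idempotents splitting a fibre can be approximated, and then lifted by Hensel's lemma, over an étale neighbourhood in $D_+\setminus S$.

Each such local trivialization identifies $Y_{m_0}$ with $Y_{m_1}$. The identification does not depend on the trivialization, because $T'$ is geometrically connected. These identifications therefore descend to $D_+\setminus S$. They extend across $S$ by normality. ∎

## 5. A field with commuting automorphisms

Fix $\sigma\in\mathcal H$ and a rational number $\varepsilon>0$. All field automorphisms below are isometric.

Let $\Lambda$ be the completed algebraic closure of $\overline{\mathbb Q}_p(\pi)$, where $\pi$ is a variable with Gauss valuation $v(\pi)=\varepsilon$. Extend $\sigma$ to $\Lambda$ so that it fixes $\pi$.

Let $K_0$ be the completion of $\Lambda(t_i:i\in\mathbb Z)$ for the Gauss norm with $|t_i|=1$, and let $\Omega$ be its completed algebraic closure. All these fields have value group $\mathbb Q$. Hence the inertia group $\mathcal I$ of $K_0$ is a pro-$p$ group.

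For finite $J\subset\mathbb Z$, let $\Omega_J\subset\Omega$ be the completed algebraic closure of $\Lambda(t_j:j\in J)$. Call an automorphism of $\Omega_J$ or $\Omega$ *admissible* if it stabilizes $\Lambda$ and fixes the variables $t_j$. Call it *inertial* if it also acts trivially on $\Lambda$ and on the residue field.

**Lemma 5.1.**

1. *Admissible automorphisms of $\Omega_J$ and $\Omega_{J'}$ that agree on $\Omega_{J\cap J'}$ have a common extension to $\Omega_{J\cup J'}$.*
2. *Let $\psi$ be an automorphism of $\Omega$ that stabilizes $\Lambda$ and satisfies $\psi(t_i)=t_{i+n}$, where $n\geq1$. An admissible automorphism of $\Omega_{[1,n]}$ that commutes with $\psi$ on $\Lambda$ extends to an admissible automorphism of $\Omega$ commuting with $\psi$.*

*In both parts, inertial automorphisms have inertial extensions.*

*Proof.* (1) Put $F=\Omega_{J\cap J'}$. The field $\Omega_J$ is the completed algebraic closure of a Gauss field over $F$. By the Grauert–Remmert stability theorem [BGR, §5.3.2], finite extensions of that Gauss field have orthonormal bases over it. Clearing denominators and approximating, we see that every finite-dimensional $F$-subspace of $\Omega_J$ has an orthonormal basis.

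The residue fields of $\Omega_J$ and $\Omega_{J'}$ are algebraically independent over the algebraically closed residue field of $F$, and so are linearly disjoint over it. The bases above therefore remain orthonormal over $\Omega_{J'}$.

Thus $\Omega_J\otimes_F\Omega_{J'}$ embeds in $\Omega$, and the tensor product of the two automorphisms is an isometry. The residue field of the compositum is generated by the two residue fields. Now extend to the completed algebraic closure. In the inertial case, correct the extension by a Galois element so that it acts trivially on the residue field.

(2) Let $g_1$ be the given automorphism. By (1), we can inductively choose $g_m$ on $\Omega_{[1,mn]}$ extending both $g_{m-1}$ and $\psi g_{m-1}\psi^{-1}$. These two agree on $\Omega_{[n+1,(m-1)n]}$ by the preceding step, or by hypothesis when $m=2$. The maps $\psi^jg_m\psi^{-j}$ are mutually compatible, and define the extension on a dense subfield. ∎

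Extend the $\Lambda$-linear shift $t_i\mapsto t_{i+1}$ to an automorphism $\tau$ of $\Omega$. By Lemma 5.1(2) with $n=1$, there is an admissible extension $\tilde\sigma$ of $\sigma$ commuting with $\tau$. For $n\ge1$, put
$$\varphi=\tau^n\tilde\sigma,\qquad \Gamma=C_{\mathcal I}(\varphi),\qquad x_i=\pi^it_i.$$

Define semilinear automorphisms of $\mathbb G_{m,\Omega}^{\rm an}$ by their action on $\Omega$-points:
$$\Phi(z)=\pi^n\varphi(z),\qquad \rho(z)=\pi\tau(z).$$
Then $\Phi(x_i)=x_{i+n}$ and $\rho(x_i)=x_{i+1}$. The map $\Phi$ translates valuations by $L=n\varepsilon$. The group $\Gamma$ acts by $z\mapsto g(z)$ and fixes every $x_i$. Both $\rho$ and $\Gamma$ commute with $\Phi$, and $\rho$ normalizes $\Gamma$.

**Lemma 5.2.** *Let $Y$ be a $G$-cover of $\mathbb G_m^{\rm an}$ unramified outside $\{x_j\}$. Put*
$$A_i=A([i\varepsilon-1,\,i\varepsilon+1]),\qquad J_i=\{j:|j-i|\varepsilon<R+2\}.$$
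*Then $Y|_{A_i}$ is the restriction of a cover of $\mathbb P^1$ defined over a finite extension of $\Lambda(t_j:j\in J_i)$.*

*Proof.* By Lemma 4.1, the restriction of $Y$ to $|v(z)-i\varepsilon|<R+2$ extends to $\mathbb P^1$. Use Proposition 4.2 to move each branch point outside this annulus, other than $0$ and $\infty$, to a new point of $\Lambda$ with the same valuation. This does not change the cover over $A_i$. Finally, a cover of $\mathbb P^1$ in characteristic zero is defined over a finite extension of any field containing its branch points. ∎

## 6. Counting covers of the twisted Tate curve

Let $\alpha\in\mathrm{Aut}(G)$. A *twisted cover* is a $G$-cover $Y$ of $\mathbb G_{m,\Omega}^{\rm an}$, together with an automorphism $\Phi_Y$ above $\Phi$ satisfying
$$\Phi_Y(yg)=\Phi_Y(y)\alpha(g).$$
Its automorphism group is isomorphic to a subgroup of $G$.

Fix compatible primitive roots of unity $\zeta_e$. The *local monodromy* at a point of ramification index $e$ is the element of its stabilizer that multiplies a local parameter by $\zeta_e$, to first order. If this element is $g$ at $y$, then $\alpha(g)$ acts at $\Phi_Y(y)$ by $\sigma(\zeta_e)$. So the local monodromy at $\Phi_Y(y)$ is $\theta(g)$.

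Call a cover of an annulus *Kummer* if each component is given by some $z^{1/m}$. Kummer $G$-covers extend uniquely to algebraic étale covers of $\mathbb G_m$. They are classified by their monodromy $b\in G$ at $0$, up to conjugacy, and have automorphism group $C_G(b)$. Transport by $(\Phi,\alpha)$ again replaces $b$ by $\theta(b)$.

We use the $p$-adic Riemann existence theorem of Gabber and Lütkebohmert ([Lü]; [Ra, Theorem 2.4.3]) in the following form.

**(GL)** For each $d$ there is a constant $R'$ such that every finite étale cover of $A([a,b])$ over $\Omega$ of degree at most $d$ is Kummer over $A([a+R',b-R'])$.

**Proposition 6.1.** *Let $n$ be sufficiently large in terms of $|G|$ and $\varepsilon$. Let $c_1,\dots,c_n$ be conjugacy classes of $G$, with class sums $c_i^+$. Then*
$$\sum_{(Y,\Phi_Y)}\frac1{|\mathrm{Aut}(Y,\Phi_Y)|}=\mathrm{Tr}\big(\theta\circ c_1^+\cdots c_n^+\mid Z(\overline{\mathbb Q}_pG)\big).$$
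*The sum runs over isomorphism classes of twisted covers unramified outside $\{x_j\}$, with monodromy class $c_i$ at $x_i$ for $1\le i\le n$. In particular, there are finitely many such covers.*

*Proof.* The sum makes sense in $[0,\infty]$ for any points $x_1,\dots,x_n\in\Omega^\times$ in distinct $\Phi$-orbits, with branching allowed in those orbits. We show that it is independent of these points, and then evaluate it.

*Step 1: moving one orbit.*

Let one point $x=x_i$ vary in $A((c-1,c+1))$, with $c$ rational, avoiding the other orbits. Assume that $L>2R+6$. Consider the annuli
$$A_{\rm in}=A((c-R-2,\ c+R+2)),\qquad A_{\rm out}=A((c+R+1,\ c+L-R-1)).$$
A twisted cover amounts to covers of these two annuli, with gluing isomorphisms on the two end annuli of width one. One of the gluings is twisted by $(\Phi,\alpha)$. The orbit of $x$ does not meet $A_{\rm out}$, and meets $A_{\rm in}$ only in $x$.

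Our sum therefore equals
$$\sum_{Y_{\rm out}}\frac{N(Y_{\rm out},x)}{|\mathrm{Aut}\,Y_{\rm out}|},$$
where $N(Y_{\rm out},x)$ counts covers of $A_{\rm in}$ with the prescribed monodromy classes, equipped with the two gluing isomorphisms.

Fix $Y_{\rm out}$. By Lemma 4.1, the two end covers it determines extend to covers $E_+$ and $E_-$ of the discs $v(z)>c+R+1$ and $v(z)<c-R-1$. Gluing gives
$$N(Y_{\rm out},x)=\sum_Z\frac{|\mathrm{Aut}E_+|\,|\mathrm{Aut}E_-|}{|\mathrm{Aut}Z|}.$$
Here $Z$ runs over the $G$-covers of $\mathbb P^1$ that have the prescribed branching in $A_{\rm in}$ and are isomorphic to $E_\pm$ over the two discs.

The sum $\sum_Z1/|\mathrm{Aut}Z|$ is $|G|^{-2}$ times the number of points with these properties in the fibre of the Hurwitz curve at $x$. Local monodromy classes are locally constant on that curve. By Proposition 4.2, the conditions over the discs are constant on each component above $A((c-1,c+1))$. Each component has constant degree, so $N(Y_{\rm out},x)$ is independent of $x$.

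*Step 2: evaluation.*

After finitely many such moves, $v(x_i)=0$ for $1\le i\le n$. Assume that $L>2R'+4$. By (GL), a twisted cover is Kummer on the annuli $|v(z)\pm L/2|<1$.

Restrict it to $|v(z)|<L/2+1$, and fill in both ends by Kummer covers. We obtain a cover of $\mathbb P^1$ unramified outside $\{0,\infty,x_1,\dots,x_n\}$. It comes with an isomorphism from the $(\Phi,\alpha)$-transport of its Kummer cover at $\infty$ to its Kummer cover at $0$. By (GL) again, this construction is an equivalence of groupoids.

By the classical Riemann existence theorem, the covers of $\mathbb P^1$ correspond to tuples $(b,g_1,\dots,g_n)$ with $g_i\in c_i$, modulo conjugation. In the coordinate $z$, the two Kummer covers have invariants $b$ and $bg_1\cdots g_n$. So our sum is
$$\frac1{|G|}\sum_{b\in G}|C_G(b)|\cdot\#\{(g_i)\in c_1\times\dots\times c_n:\ \theta(bg_1\cdots g_n)\text{ is conjugate to }b\}.$$
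This is the stated trace, computed in the basis of class sums. ∎

## 7. Proof of Theorem B

### 7.1 The alternating sum as a $p$-adic limit

Let $\mathcal O$ be the valuation ring of $\overline{\mathbb Q}_p$, with maximal ideal $\mathfrak m$, and let $e_B\in\mathcal OG$ be the block idempotent. Put
$$\xi=-e_B\sum_{u\ne1}u=\sum_{g\in G}\xi(g)\,g,$$
where $u$ runs over the nontrivial $p$-elements. This central element is $\theta$-invariant. We have
$$\xi(g)=-\frac1{|G|}\sum_{u\ne1}\ \sum_{\chi\in\mathrm{Irr}(B)}\chi(u)\chi(g^{-1}),$$
so block orthogonality gives $\xi(g)=0$ for $p$-regular $g$.

By Frobenius's theorem, the sum of a character over all $p$-elements is divisible by $|G|_p$. Since $B$ has positive defect, it follows that $\omega_\chi(\xi)\equiv1\pmod{\mathfrak m}$ for $\chi\in\mathrm{Irr}(B)$. For all other $\chi$ we have $\omega_\chi(\xi)=0$.

Let $\xi_C$ be the restriction of $\xi$ to $G_C$, and let $\chi\in\mathrm{Irr}(G_C)$. By the definition of block induction, $\omega_\chi(\xi_C)$ is congruent to $1$ if $\chi$ belongs to $B$, and to $0$ otherwise. Put
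$$T_n=\sum_C(-1)^{|C|}\,\mathrm{Tr}\big(\theta_C\circ\xi_C^{\,n}\mid Z(\overline{\mathbb Q}_pG_C)\big),$$
summing over the $\gamma$-stable classes of chains. By (2.1), $T_{p^k}$ converges $p$-adically to the integer in Theorem B. It remains to prove the following.

**Claim.** *For every $s\geq1$, we have $|G|\,T_{p^k}\in p^s\mathcal O$ for all large $k$.*

Fix $s$. Choose a rational $\varepsilon>0$ with
$$(|G|+1)\,p^s\varepsilon\le w(|G|!),\tag{7.1}$$
where $w$ is the constant of Proposition 3.2. Make the construction of §5, with $n=p^k$ large and $k\ge s$.

### 7.2 A sum over twisted covers

Let $\mathcal S$ be the finite set of isomorphism classes of twisted $G$-covers unramified outside $\{x_j\}$. For $Y\in\mathcal S$ with monodromy $g_i$ at $x_i$, put
$$\mathrm{wt}(Y)=\prod_{i=1}^n\xi(g_i).$$

A *marking* of $Y$ is a locally constant map $\mu$ from $Y$ to the set of chains such that $\mu(yg)=\mu(y)^g$ and $\mu(\Phi_Yy)=\alpha(\mu(y))$. Its image is an $\alpha$-stable class of chains $C$. Let $\eta(Y)$ be the sum of $(-1)^{|C|}$ over all markings.

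Taking $\mu^{-1}(C)$ identifies the groupoid of marked covers of type $C$ with the groupoid of twisted covers for $(G_C,\alpha_C)$. The inverse is induction of torsors. Proposition 6.1, applied to each $G_C$, gives
$$T_n=\sum_{Y\in\mathcal S}\frac{\mathrm{wt}(Y)\,\eta(Y)}{|\mathrm{Aut}(Y,\Phi_Y)|}.\tag{7.2}$$

Let $Y^\circ$ be a connected component of $Y$, with stabilizer $H\le G$. Choose $g\in G$ with $\Phi_Y(Y^\circ)g=Y^\circ$, and put $\alpha'(h)=\alpha(h)^g$. Then $\alpha'$ stabilizes $H$, and markings correspond to chains fixed by $H$ and $\alpha'$. Lemma 2.1 with $U=O_p(H)$ shows that
$$O_p(H)\ne1\ \Longrightarrow\ \eta(Y)=0.\tag{7.3}$$

The group $\Gamma$ and the map $\rho$ act on $\mathcal S$ by transport of structure. They preserve the summands of (7.2). For $\rho$, this uses $\xi(g_{i+n})=\xi(\theta g_i)=\xi(g_i)$.

Since $\Gamma$ is pro-$p$, each of its elements has an $m$-th root for every $m$ prime to $p$. Its image in $\mathrm{Sym}(\mathcal S)$ is therefore a $p$-group. Choose $m$ prime to $p$ such that $\rho^m$ acts with $p$-power order. As $\rho$ normalizes $\Gamma$, the images of $\Gamma$ and $\rho^m$ generate a $p$-group $\mathcal P$.

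Every $\mathcal P$-orbit of size at least $p^s$ has size divisible by $p^s$. By (7.2) and (7.3), the Claim follows from the next proposition.

### 7.3 Small orbits

**Proposition 7.1.** *For $k$ large, if $\mathrm{wt}(Y)\ne0$ and the $\mathcal P$-orbit of $Y$ has fewer than $p^s$ elements, then $O_p(H)\ne1$.*

*Proof.* *Step 1: $Y^\circ$ is connected over every closed annulus of width at least $w(|G|!)$.*

The element $\rho^{mp^s}$ fixes the class of $Y$, so it lifts to $Y$. Since $\gcd(mp^s,n)=p^s$, a product of powers of this lift and of $\Phi_Y$ translates valuations by $\delta=p^s\varepsilon$. After composition with an element of $G$, it stabilizes $Y^\circ$.

So the number $\nu_j$ of components of $Y^\circ$ over $A([a\delta,(a+j)\delta])$ is independent of $a\in\mathbb Z$. The sequence $\nu_j$ is nonincreasing, and $\nu_1\le|G|$. Hence $\nu_j=\nu_{j+1}$ for some $1\le j\le|G|$.

Consecutive annuli $A([a\delta,(a+j+1)\delta])$ overlap in annuli of width $j\delta$. The components over each overlap correspond bijectively to those over either annulus. Gluing shows that $Y^\circ$ has $\nu_j$ components, so $\nu_j=1$. The assertion follows from (7.1).

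*Step 2: for some $i$, the isomorphism class of $Y|_{A_i}$ is fixed by $\mathcal I$.*

For $n$ large, there are $p^s$ indices $i$ whose sets $J_i$ are disjoint and contained in $[1,n]$. Suppose that for each of them some $g_i\in\mathcal I$ moves the class of $Y|_{A_i}$. By Lemma 5.2, the effect of an element of $\mathcal I$ on this class depends only on its restriction to $\Omega_{J_i}$.

Choose any subset of these indices. By Lemma 5.1, some element of $\Gamma$ restricts to $g_i$ on $\Omega_{J_i}$ for the chosen indices, and to the identity for the others. Distinct subsets give nonisomorphic covers. The orbit of $Y$ then has at least $2^{p^s}$ elements, a contradiction.

*Step 3: descent.*

Fix $i$ as in Step 2. Let $K$ be the completed maximal unramified extension of $K_0$, so that its absolute Galois group is $\mathcal I$. With $t=t_i$ and $\partial=\partial/\partial t_i$, it satisfies the hypotheses of §3.

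Rescale $z$ by $\pi^i$, so that $A_i$ becomes $A([-1,1])$. The branch point $x_i$ becomes $t$. Its ramification index is divisible by $p$, because $\mathrm{wt}(Y)\neq0$. The other branch points become $\pi^{j-i}t_j$ with $j\neq i$, and these are killed by $\partial$.

By Lemma 5.2, the connected $H$-cover $Y^\circ|_{A_i}$ has a model $Y'$ over a finite Galois extension $K'/K$. Enlarge $K'$ to split the fibre above some unramified $K$-rational point.

By Step 2, each Galois conjugate of $Y'$ is isomorphic over $\Omega$ to a component of $Y|_{A_i}$. It is therefore isomorphic to $Y'$ as a cover of $A_i$. Such an isomorphism is determined by the image of one point in the split fibre, so it is defined over $K'$.

Thus $Y'$, regarded as a cover of the annulus over $K$, is Galois. Its group $\tilde E$ contains $H$ as a normal subgroup, and $\tilde E/H=\mathrm{Gal}(K'/K)$ is a $p$-group.

Suppose that $O_p(H)=1$, and put $E=\tilde E/O_p(\tilde E)$. Then $H$ embeds in $E$, and $O_p(E)=1$. The group $C_E(H)$ is a central extension of a $p$-group by $Z(H)$, so it is nilpotent. Its Sylow $p$-subgroup is normal in $E$, hence trivial. Consequently $C_E(H)=Z(H)$ and
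$$|E|\le|Z(H)|\,|\mathrm{Aut}H|\le|G|!.$$

Put $Z=Y'/O_p(\tilde E)$. The inertia group at $z=t$ lies in $H$, so the ramification index of $Z$ there is still divisible by $p$. By Step 1, $Z$ is connected over every subannulus of width $w(|G|!)$. Proposition 3.2 gives $O_p(E)\ne1$, a contradiction. ∎

This proves the Claim. Theorem B, Theorem A(1) and Corollary C follow.

## 8. Proof of Theorem A(2)

Replace $\mathcal H$ by its finite cyclic quotient acting on the $|G|_{p'}$-th roots of unity. Call a finite group $\mathcal A$ *hypoelementary* if $\mathcal A/O_p(\mathcal A)$ is cyclic. Conlon's theorem [CR, §81] says that two finite sets with an action of a finite group have isomorphic permutation modules over $\mathbb Z_p$ exactly when every hypoelementary subgroup has equally many fixed points on them.

Let $\mathcal A\le\mathrm{Out}(G)\times\mathcal H$ be hypoelementary and stabilize $B$. We may assume that $B$ has positive defect. Write $\langle\ \rangle_{\mathcal A}$ for the signed count of $\mathcal A$-stable $G$-orbits. The cancellation for $\mathcal W$ and the induction in §2 apply unchanged to $\mathcal A$. So it suffices to prove that $\langle\mathcal L\rangle_{\mathcal A}=0$.

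By the Frattini argument, $\mathcal A$ is the image of a hypoelementary subgroup of $\mathrm{Aut}(G)\times\mathcal H$. Replace $\mathcal A$ by that subgroup, and put
$$P=O_p(\mathcal A)\cap\mathrm{Aut}(G),\qquad \hat G=G\rtimes P.$$
The group $\mathcal A/P$ is abelian with cyclic $p$-part and cyclic $p'$-part. Let $\gamma\in\mathcal A$ map to a generator.

Put $\mathbb F=\overline{\mathbb F}_p$. For a direct summand $V$ of a permutation $\mathbb F\langle\gamma\rangle$-module, let $\mathrm{tr}\,V$ be the trace of $\gamma$ on its unique $p$-permutation lift to characteristic zero. For a finite $\mathcal A$-set $X$, the Brauer quotient of $\mathbb F[X]$ at $P$ is $\mathbb F[X^P]$. Its trace is $|X^{\mathcal A}|$.

For a subgroup $M\le G$, put $e_M=(\bar e_B|_M)^{p^k}\in Z(\mathbb FM)$, with $k$ fixed and large. Then $e_{G_C}$ is the sum of the blocks of $G_C$ that induce to $B$. For a $p$-subgroup $Q\le\hat G_C$ we have $\mathrm{Br}_Q(e_{G_C})=e_{C_{G_C}(Q)}$.

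The reductions of the irreducible Brauer characters form a basis of the $\mathbb F$-valued class functions on $p$-regular elements. Hence $\beta\mapsto\sum_g\overline{\beta(g^{-1})}\,g$ identifies the permutation module on the Brauer characters of $G_C$ belonging to $B$ with $e_{G_C}$ times the span of the $p$-regular class sums. This identification is equivariant.

Now take Brauer quotients at $P$. In the span of the class sums, the surviving classes are those whose defect group $Q$ in $\hat G_C$ satisfies $QG=\hat G$. Filter their span by $|Q|$. This filtration splits as a filtration of permutation modules, and multiplication by $e_{G_C}$ preserves it. So the image of $e_{G_C}$ is isomorphic to the sum of its images on the graded pieces.

By the Brauer correspondence for conjugacy classes, $\mathrm{Br}_Q$ identifies the piece with defect group $Q$ with
$$V(C,Q)=e_{C_{G_C}(Q)}\cdot\mathrm{span}_{\mathbb F}\{c^+\}.$$
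Here $c$ runs over the $N_{\hat G_C}(Q)$-classes of $p$-regular elements of $C_{G_C}(Q)$ with defect group $Q$. This module depends only on $Q$ and $N_{\hat G_C}(Q)$. We obtain
$$\langle\mathcal L\rangle_{\mathcal A}=\sum_{(C,Q)}(-1)^{|C|}\,\mathrm{tr}\,V(C,Q),\tag{8.1}$$
summed over the $\gamma$-stable $G$-classes of pairs with $Q\le\hat G_C$ a $p$-subgroup and $QG=\hat G$.

Lemma 2.1 with $U=Q\cap G$ cancels the terms with $Q\cap G\ne1$. Fix one of the remaining $\gamma$-stable classes of subgroups $Q$, and adjust $\gamma$ by an inner automorphism so that it stabilizes $Q$. Put $M=C_G(Q)$, so that $N_{\hat G}(Q)=Q\times M$.

Suppose that $Q$ does not centralize every term of $C$. Let $Q_i$ be the first term it does not centralize. The group $C_{Q_i}(Q)$ is nontrivial. Delete it from $C$ if it equals $Q_{i-1}$, and insert it otherwise. This involution preserves $N_{\hat G_C}(Q)$, so only the chains of $M$ remain.

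The remaining sum for $Q$ is exactly what (8.1) gives, after the first cancellation, for the group $M$, the idempotent $\mathrm{Br}_Q(\bar e_B)$ and $P=1$. By (2.2), it vanishes provided that every block of $M$ in $\mathrm{Br}_Q(\bar e_B)$ has positive defect.

A block of defect zero there would be a block of $N_{\hat G}(Q)=Q\times M$ with defect group $Q$. By the first main theorem, $Q$ would be a defect group of a block of $\hat G$ covering $B$. Then $Q\cap G=1$ would be a defect group of $B$, contrary to assumption. Hence $\langle\mathcal L\rangle_{\mathcal A}=0$. ∎
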